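\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\allowdisplaybreaks

\title[Periodic generalized Zakharov-Kuznetsov equations]{Well-posedness in the energy space for the periodic generalized Zakharov-Kuznetsov equations with polynomial nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

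\begin{abstract}
We study the generalized Zakharov-Kuznetsov equations on an arbitrary rectangular two-dimensional torus, with a polynomial nonlinearity of degree at least three. We prove that they are unconditionally locally well-posed in the energy space $H^1$, and that smoothness persists for as long as the $H^1$ norm stays bounded. This yields global well-posedness and global regularity for all defocusing equations, for small data in general, and for the focusing modified equation below the mass of the ground state. The proof combines a normal form reduction with counting estimates for the near-resonant interactions.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Cauchy problem for the periodic generalized Zakharov-Kuznetsov equations
\begin{equation}\label{eq:gzk}
\begin{cases}
\partial_t u+\partial_x\Delta u+\partial_xP(u)=0,\\
u(0)=g\in H^s(\T^2),
\end{cases}
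\qquad \T^2=(\R/2\pi\Z)\times(\R/2\pi\gamma^{-1}\Z),
\end{equation}
where $u=u(t,x,y)$ is real-valued, $P$ is a real polynomial and $\gamma>0$. Every rectangular torus takes this form after scaling. The quadratic equation is a model for ion-acoustic waves in a magnetized plasma \cite{ZK}, and $P(u)=\pm u^3$ gives the modified Zakharov-Kuznetsov equation. With $\mathcal P(u):=\int_0^uP$, smooth solutions conserve
\begin{align*}
&\int u(t,x,y)\,dx, &&\text{(the $x$-mean, for each $y$)}\\
&\int_{\T^2}u^2, &&\text{(the mass)}\\
&E(u):=\int_{\T^2}\tfrac12|\nabla u|^2-\mathcal P(u). &&\text{(the energy)}
\end{align*}
These quantities control at most the $H^1$ norm, whereas the classical energy method requires $s>2$. To obtain global solutions from them, even for smooth data, one has to close this gap.

On $\R^2$ and on $\R\times\T$ the gap is closed by Picard iteration; see \cite{Fa,LP} and \cite{MP,FM,NK}, respectively. These works use smoothing effects that come from the unbounded $x$ direction. On $\T^2$ the earlier results are as follows.

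\noindent\textbf{Case $\deg(P)=2$:} Linares, Panthee, Robert and Tzvetkov \cite{LPRT} proved local well-posedness for $s>\frac53$. They also showed that the flow is not uniformly continuous, so that the problem is quasilinear. The threshold was lowered to $s>\frac32$ by Schippa \cite{Sc}, and to $s>1$ by Kinoshita and Schippa \cite{KS}, who used a nonlinear Loomis-Whitney inequality for three-wave interactions.

\noindent\textbf{Case $\deg(P)\geq3$:} The argument of \cite{LPRT} bounds $\nabla u$ in $L^1_tL^\infty$ by a short-time Strichartz estimate that requires $s>\frac53$, and is insensitive to the degree. Kenig, Pavlovi\'c, Staffilani and Velasco \cite{KPSV} recently used an approach of this kind to prove local well-posedness for a complex-valued modified equation on $\T^2$. To our knowledge, well-posedness in $H^1(\T^2)$ has been open for every $P$ of degree at least three, and so has the global existence of smooth solutions. We settle both questions.

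\subsection{Main results}
In the following statements $\gamma>0$ is arbitrary and $\deg(P)\geq3$.

\begin{thm}\label{thm:lwp}
For every $R>0$ there is $T>0$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\|g\|_{H^1}\leq R$, then \eqref{eq:gzk} has a solution $u\in C([-T,T],H^1)$, which conserves mass and energy. On any time interval containing $0$ there is at most one distributional solution in $L^\infty_tH^1$.
\item The map $g\mapsto u$ is continuous from this ball of $H^1$ to $C([-T,T],H^1)$.
\item If moreover $g\in H^s$ with $s\geq\frac52$, then $u$ is continuous with values in $H^s$ on the whole maximal interval of existence of the $H^1$ solution.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:global}
The solution is global and bounded in $H^1$ in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item $P$ has odd degree and negative leading coefficient, and $g\in H^1$ is arbitrary.
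\item $P$ is arbitrary and $\|g\|_{H^1}$ is sufficiently small.
\item $P(u)=u^3$ and $\|g\|_{L^2(\T^2)}<\|Q\|_{L^2(\R^2)}$, where $Q$ is the ground state of $\Delta Q-Q+Q^3=0$.
\end{enumerate}
In these cases smooth data produce solutions in $C^\infty(\R\times\T^2)$.
\end{cor}

Both statements are derived from a Lipschitz estimate in a weak norm.

\begin{thm}\label{thm:lip}
Let $u,\tilde u\in L^\infty([0,T],H^1)$ be distributional solutions of norm at most $R$ whose data $g,\tilde g$ have the same $x$-mean. Then, with $C=C(R,P,\gamma)$,
\[
\big\||D_x|^{-\frac12}(u-\tilde u)(t)\big\|_{L^2}\leq Ce^{Ct}\big\||D_x|^{-\frac12}(g-\tilde g)\big\|_{L^2},\qquad 0\leq t\leq T.
\]
\end{thm}

\begin{remark}
No Diophantine property of $\gamma$ is used. We do not treat persistence of $H^s$ regularity for $1<s<\frac52$, and we make no claim for $s<1$.
\end{remark}

\subsection{Basic notations}
\begin{itemize}
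\item The constants in $\lesssim$ and $\approx$ may depend on $\gamma$ and $P$, and from Section \ref{sec:energy} on also on $R$.
\item Frequencies are $k=(\xi,\eta)\in\Z\times\gamma\Z$. The components of a vector $b$ are $\xi_b,\eta_b$, and $b\wedge c:=\xi_b\eta_c-\xi_c\eta_b$.
\item $\cL:=\partial_t+\partial_x\Delta$. The free evolution $S(t)$ has symbol $e^{it\omega(k)}$, where $\omega(k):=\xi\eta^2+\xi^3$.
\item For dyadic $N\geq2$, $\Pi_N$ is the sharp projection to $N\leq|k|<2N$, and $\Pi_1$ is the projection to $|k|<2$. The \emph{spectrum} of a function is its spatial Fourier support.
\item Space-time norms are taken over $[0,1]\times\T^2$ unless an interval is indicated. We write $\langle\phi\rangle_I$ for the average of $\phi$ over $I$, and $\mathcal M$ for the Hardy-Littlewood maximal operator on $[0,1]$.
\item If $\cL f=\partial_xF$, where $F$ has zero $x$-mean, we set
\[
[f](t):=\big(\|f(t)\|_{L^2}^2+\|F(t)\|_{L^2}^2\big)^{\frac12},\qquad \|f\|_{Z^p}:=\|[f]\|_{L^p(0,1)}.
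\]
Bounded Fourier multipliers act boundedly on $Z^p$, and $\sum_N[\Pi_Nf]^2=[f]^2$.
\end{itemize}

\subsection{Comments on the proof}
We follow the scheme that Shin \cite{Shin} used for the periodic dispersion generalized Benjamin-Ono equations with polynomial nonlinearity. The frequency domain is divided according to the size of the resonance function, and the non-resonant part is differentiated by parts in time, as in \cite{Sh,BIT}. The worst near-resonant terms cancel after symmetrization. The others are estimated by Strichartz estimates for the solution itself, on frequency-dependent time intervals, as in \cite{BGT,KT,MV,MT}. Shin also singles out the part of the solution whose distance from the characteristic surface is at least the size of the group velocity. The same scale governs our decomposition.

The cancellation comes from measuring the difference of two solutions in the norm $\||D_x|^{-1/2}\cdot\|_{L^2}$, which is the analogue of the symplectic norm for KdV \cite{CKSTT}. In this norm the transport of high frequencies by low ones drops out. What remains is a product of three waves $f_1,f_2,f_3$ and a coefficient $V$, where $V$ collects all other factors and has frequency $K$.

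We never use the resonance function of the whole product. Instead we attach $V$ to one wave, say to $f_3$, which has frequency $M$. The product $f_3V$ lies essentially within distance $KM^2$ of the characteristic surface. Hence differentiation by parts with the \emph{three-wave} resonance function is effective above this threshold, whatever the degree of $P$. Below the threshold we prove a bilinear estimate for $f_1f_2$ that costs $K^{1/2}$. It uses transversality, which is also the mechanism in \cite{KS}, and it uses curvature where transversality fails. The wave that carries $V$ is chosen accordingly. Finally, a Strichartz estimate with a small power gain shows that multiplication by $V$ gains $K^{-1/2-\delta}$, so the sum over $K$ converges.

\subsection{Outline of the paper}
Section \ref{sec:res} describes the resonant set, and Section \ref{sec:nf} contains the normal form reduction. Section \ref{sec:prelim} collects elementary tools. The linear and bilinear estimates are proved in Section \ref{sec:str} and combined in Section \ref{sec:energy}. The main results are deduced in Section \ref{sec:wp}.

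\section{Analysis of the resonance function}\label{sec:res}
We will rescale the $\xi$ variable, so we work with the family
\[
\omega_\mu(k):=\xi\eta^2+\mu\xi^3,\qquad0\leq\mu\leq1,\qquad \omega_1=\omega.
\]
Let $\Theta$ be the symmetric trilinear form with $\Theta(k,k,k)=\omega_\mu(k)$, and let $\sH(k)=6\Theta(k,\cdot,\cdot)$ be the Hessian. Then $\sH$ is linear in $k$, and
\begin{equation}\label{eq:hess}
\nabla\omega_\mu(b)-\nabla\omega_\mu(c)=\tfrac12\sH(b+c)(b-c),\qquad\det\sH(k)=4(3\mu\xi^2-\eta^2).
\end{equation}
For $a+b+c=0$ the resonance function is
\[
\Omega_\mu(b,c):=\omega_\mu(a)+\omega_\mu(b)+\omega_\mu(c)=3\Theta(a,b,c),\qquad\Omega:=\Omega_1.
\]
For $k_1+\dots+k_4=0$ we have
\begin{equation}\label{eq:four}
\sum_{j=1}^4\omega_\mu(k_j)=3\Theta(k_1+k_4,k_2+k_4,k_3+k_4).
\end{equation}

\begin{lem}\label{lem:geom}
Let $k_1,k_2,k_3\in\R^2\setminus\{0\}$ satisfy $\sum k_j=0$ and $\sum\omega_\mu(k_j)=0$. Assume that the $\xi_j$ are not all zero, and that $\mu,\eta_1,\eta_2,\eta_3$ are not all zero. Then the three points $\nabla\omega_\mu(k_j)$ are distinct. If they lie on a line with unit normal $e$, then at least two of the numbers $e\cdot\sH(k_j)e$ are nonzero.
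\end{lem}
\begin{proof}
Suppose that $\nabla\omega_\mu(k_2)=\nabla\omega_\mu(k_3)$, and put $\zeta=(k_2-k_3)/2$. Then $\sH(k_1)\zeta=0$, and so
\[
0=\Theta(k_1,k_2,k_3)=\tfrac14\omega_\mu(k_1)-\Theta(k_1,\zeta,\zeta)=\tfrac14\omega_\mu(k_1).
\]
If $\xi_1=0$, then $\sH(k_1)$ is invertible, so $\zeta=0$ and all $\xi_j$ vanish. Otherwise $\mu=\eta_1=0$, and $\sH(k_1)\zeta=0$ gives $\eta_\zeta=0$, so all $\eta_j$ vanish. Both conclusions are excluded.

The numbers $e\cdot\sH(k_j)e$ have sum zero, so it suffices to show that they do not all vanish. Suppose that they do. If the linear form $\Theta(e,e,\cdot)$ is nonzero, then $k_j=t_jk$ for some $k$ and some $t_j\neq0$. The resonance condition gives $\omega_\mu(k)=0$, which is excluded by the assumptions. If $\Theta(e,e,\cdot)=0$, then $\mu=0$ and $e=(\pm1,0)$. Since $e\cdot\nabla\omega_0(k_j)=\pm\eta_j^2$ is independent of $j$ and $\sum\eta_j=0$, all $\eta_j$ vanish. This is also excluded.
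\end{proof}

\section{Normal form reduction}\label{sec:nf}
\subsection{The equation for the difference}
Let $u,\tilde u$ be as in Theorem \ref{thm:lip}. Such solutions are weakly continuous in $H^1$ and conserve the $x$-mean. By Sobolev embedding, $P(u)$ is bounded in $W^{1,r}$ for all $r<2$, and hence in $H^s$ for all $s<1$. The difference $w:=u-\tilde u$ has zero $x$-mean and solves
\begin{equation}\label{eq:diff}
\cL w=-\partial_x(zw),\qquad z:=\frac{P(u)-P(\tilde u)}{u-\tilde u},
\end{equation}
where $z$ is a polynomial in $u,\tilde u$. Put $W:=|D_x|^{-1/2}w$, and let $w_\pm$ be the parts of $w$ with $\pm\xi>0$. Since $\cL W\in L^\infty_tL^2$, we may compute
\begin{equation}\label{eq:energy}
\frac d{dt}\|W\|_{L^2}^2=2i\int_{\T^2}z(w_++w_-)(w_+-w_-)=-4\operatorname{Im}\int_{\T^2}zw_+^2.
\end{equation}
The interactions in which the two copies of $w$ have $x$-frequencies of opposite sign have cancelled.

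\subsection{Decomposition of the frequency domain}
Consider a monomial $u_1\cdots u_n$ of $z$. By inserting factors equal to $1$ we may assume that $n\geq2$. Decompose all factors dyadically and order the frequencies, breaking ties by the index. After relabeling, the monomial is a finite sum of expressions
\begin{equation}\label{eq:V}
\sum_{K\leq N_3}\Pi_{N_3}u_1\cdot V_K,\qquad V_K:=\Pi_Ku_2\prod_{j=3}^n\Pi_{\leq K}u_j.
\end{equation}
Some of the inequalities here may be strict, which makes no difference below. The spectrum of $V_K$ lies in $|k|\leq2nK$.

\subsection{Differentiation by parts}
For a function $m(b,c)$, let $B_m(f_1,f_2)$ have Fourier coefficients $\sum_{b+c=k}m(b,c)\hat f_1(b)\hat f_2(c)$. Given $L_0>0$, set
\[
m_0:=\mathbf 1_{\{|\Omega|\leq L_0\}},\qquad m_L:=\frac L{2i\Omega}\mathbf 1_{\{L/2<|\Omega|\leq L\}}\quad\text{for }L=2L_0,4L_0,\dots.
\]
These symbols are bounded by $1$.

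\begin{lem}\label{lem:nf}
Let $G,f_1,f_2$ be trigonometric polynomials whose coefficients are absolutely continuous on an interval $J$. Then
\begin{multline*}
\int_J\!\int Gf_1f_2=\int_J\!\int GB_{m_0}(f_1,f_2)+\sum_{L>L_0}\frac2L\Big[\int GB_{m_L}(f_1,f_2)\Big]_{\partial J}\\
-\sum_{L>L_0}\frac2L\int_J\!\int\Big(\cL G\,B_{m_L}(f_1,f_2)+GB_{m_L}(\cL f_1,f_2)+GB_{m_L}(f_1,\cL f_2)\Big).
\end{multline*}
\end{lem}
\begin{proof}
We have $\widehat{\cL f}=(\partial_t-i\omega)\hat f$. For $a+b+c=0$, the operator $\partial_t-i\Omega(b,c)$ therefore acts on $\hat G(a)\hat f_1(b)\hat f_2(c)$ by applying $\cL$ to each factor in turn. Divide by $i\Omega$ where $|\Omega|>L_0$, and integrate.
\end{proof}

\section{Preliminary lemmas}\label{sec:prelim}
Here and in Section \ref{sec:str}, $\Lambda=\alpha\Z\times\gamma\Z$ with $\alpha\geq1$, and all constants are uniform in $\alpha$.

\begin{lem}\label{lem:pair}
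Let $\mathcal S\subset\Lambda^4$. Suppose that the four entries can be split into two pairs so that fixing either pair leaves at most $A$ elements of $\mathcal S$. Then $\sum_{\mathcal S}\prod_{j}|g_j(k_j)|\leq A\prod_j\|g_j\|_{\ell^2}$.
\end{lem}
\begin{proof}
Apply the Cauchy-Schwarz inequality with one pair in each factor.
\end{proof}

We often use the following fact. If $\phi$ is a quadratic polynomial on $\R$ with $|\phi''|\geq A>0$, then
\begin{equation}\label{eq:quad}
\{|\phi|\leq N\}\text{ is covered by two intervals of length }\lesssim(N/A)^{\frac12}.
\end{equation}

\begin{lem}\label{lem:conics}
Let $\Phi,\Psi$ be real polynomials of degree at most two. Suppose that
\[
|\nabla\Phi|\lesssim N^2,\qquad|\nabla\Psi|\lesssim\cB,\qquad|\nabla\Phi\wedge\nabla\Psi|\gtrsim\cJ
\]
on a convex set $U\subset\R^2$. Then $\{k\in U:|\Phi|\leq L,\ |\Psi|\leq N\}$ has diameter $\lesssim\fd:=(N^3+L\cB)/\cJ$, and it contains $\lesssim(1+\fd)(1+N^3/\cJ)$ points of $\Lambda$.
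\end{lem}
\begin{proof}
Let $k,k'$ be in the set, with midpoint $\bar k$. As the polynomials are quadratic, $|\nabla\Phi(\bar k)\cdot(k-k')|\leq2L$ and $|\nabla\Psi(\bar k)\cdot(k-k')|\leq2N$. Cramer's rule gives the bound for the diameter. At each point of $U$, one of $|\partial_\xi\Psi|,|\partial_\eta\Psi|$ is $\gtrsim\cJ/N^2$. On a horizontal line, the points of the set at which the first alternative holds lie in two intervals of length $\lesssim N^3/\cJ$. The same is true for vertical lines and the second alternative. Only $O(1+\fd)$ such lattice lines meet the set.
\end{proof}

\begin{lem}\label{lem:transfer}
Let $f$ have spectrum in $|\xi|\lesssim X$, and let $|I|=1/X$. On $I$, the function $f$ is a superposition of free solutions multiplied by indicator functions of time intervals. Their data have spectrum in that of $f$, and total $L^2$ norm $\lesssim\langle[f]\rangle_I$.
\end{lem}
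\begin{proof}
Choose $t_0\in I$ with $\|f(t_0)\|_{L^2}\leq\langle[f]\rangle_I$, and write Duhamel's formula from $t_0$. The source satisfies $\int_I\|\partial_xF\|_{L^2}\lesssim\langle[f]\rangle_I$.
\end{proof}

By Minkowski's inequality, linear and bilinear Lebesgue norm estimates for free solutions on $I$ thus extend to $f$, with $\langle[f]\rangle_I$ in place of the norm of the data. In particular, for dyadic $X\geq1$,
\begin{equation}\label{eq:sup}
\|f\|_{L^\infty_tL^2}\lesssim X^{1/p}\|f\|_{Z^p}.
\end{equation}

\section{Strichartz estimates}\label{sec:str}
\subsection{Linear estimates}
\begin{lem}\label{lem:zyg}
Let $f$ have spectrum in $|\xi|\approx X$ for some dyadic $X\geq1$. Then $\|f\|_{L^4_{t,y}L^2_x}\lesssim\|f\|_{Z^4}$. If $\|V(t)\|_{L^4_yL^\infty_x}\leq\nu(t)$, then also
\begin{equation}\label{eq:fV}
\|fV\|_{L^2_{t,x,y}}^2\lesssim\int_0^1\big(\mathcal M(\nu^4)\big)^{\frac12}[f]^2\,dt.
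\end{equation}
\end{lem}
\begin{proof}
Zygmund's inequality \cite{Zy} states that $e^{it\partial_y^2}$ maps $L^2_y$ to $L^4_{t,y}$ on a circle, over a bounded time interval. Apply it to each $x$-mode, with $t$ replaced by $\xi t$. Minkowski's inequality and Lemma \ref{lem:transfer} give $\|f\|_{L^4_IL^4_yL^2_x}\lesssim|I|^{1/4}\langle[f]\rangle_I$ for $|I|=1/X$. By H\"older's inequality, $\|fV\|^2_{L^2(I\times\T^2)}\lesssim\langle\nu^4\rangle_I^{1/2}\int_I[f]^2$. Both claims follow by summing over a partition of $[0,1]$.
\end{proof}

Bernstein's inequality turns this into an $L^4_{t,y}L^\infty_x$ bound with a loss of half a derivative. We need slightly more. Gains of this type are related to decoupling for surfaces \cite{GMO}, but an elementary count suffices here.

\begin{prop}\label{prop:L4}
If $f$ has spectrum in $|k|\leq2K$ with $K$ dyadic, then $\|f\|_{L^4_{t,y}L^\infty_x}\lesssim K^{\frac12-\frac1{160}}\|f\|_{Z^4}$.
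\end{prop}
\begin{proof}
Let $\epsilon=\frac1{40}$, and assume that $K$ is large. The part with $\xi=0$ costs $K^{1/4}$ by Bernstein's inequality in $y$. The part with $0<|\xi|\leq K^{1-\epsilon}$ costs $K^{(1-\epsilon)/2}$, by Lemma \ref{lem:zyg} and Bernstein's inequality in $x$. For the rest, Bernstein's inequality in $x$ and Lemma \ref{lem:transfer} reduce the claim to
\[
K\int_0^{1/K}\|S(t)g\|_{L^4}^4\,dt\lesssim K^{1-\epsilon}\|g\|_{L^2}^4 .
\]
Majorize $\mathbf 1_{[0,1]}(Kt)$ by $\chi(Kt)$, where $\chi\geq0$ is a Schwartz function with $\hat\chi$ supported in $[-1,1]$, and expand. We obtain a sum over the quadruples with
\[
\sum k_j=0,\qquad\Big|\sum\omega(k_j)\Big|\leq K,\qquad|k_j|\leq2K,\qquad|\xi_j|>K^{1-\epsilon}.
\]
We split them into finitely many classes, to each of which Lemma \ref{lem:pair} applies with $A\lesssim K^{1-\epsilon}$. Put $\zeta_j:=k_j+k_4$ for $j=1,2,3$, so that $\sum\zeta_j=2k_4$. The $j$th pairing consists of $\{k_j,k_4\}$ and its complement. Either of these pairs determines $\zeta_j$. Once one pair is fixed, the other is $\pm\zeta_j/2+\theta$, $\pm\zeta_j/2-\theta$, where $\theta$ lies in a translate of the lattice and
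\begin{equation}\label{eq:conic}
|\theta|\lesssim K,\qquad|\Theta(\zeta_j,\theta,\theta)-\lambda|\leq K
\end{equation}
for a fixed number $\lambda$. The second derivative of this quadratic form in $\eta_\theta$ is $\frac23\xi_{\zeta_j}$.

\noindent\textbf{Case 1: $|\xi_{\zeta_i}|\leq K^{1-2\epsilon}$ for some $i$.}
There is $j\neq i$ with $|\xi_{\zeta_j}|\gtrsim K^{1-\epsilon}$, and we use the $j$th pairing. The condition on $\zeta_i$ leaves $O(K^{1-2\epsilon})$ values of $\xi_\theta$. For each of them, \eqref{eq:quad} leaves $O(K^{\epsilon/2})$ values of $\eta_\theta$.

From now on $|\xi_{\zeta_j}|>K^{1-2\epsilon}$ for all $j$. Call a line \emph{exceptional} if it is $\{\eta=\pm\sqrt3\xi\}$, or if it is the kernel of $\Theta(\cdot,e,e)$ for a lattice vector $e$ with $0<|e|\leq K^\epsilon$. There are $O(K^{2\epsilon})$ such lines.

\noindent\textbf{Case 2: some $\zeta=\zeta_j$ has distance at least $K^{1/3}$ from all exceptional lines.}
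Use the $j$th pairing, and let $\mathfrak q(\theta)=\Theta(\zeta,\theta,\theta)$. By \eqref{eq:hess} and $|\nabla\omega(e)|\geq|e|^2$,
\[
|\det\mathfrak q|\gtrsim K^{\frac43-2\epsilon},\qquad|\mathfrak q(e)|\gtrsim K^{\frac13}|e|^2\quad\text{for lattice vectors with }|e|\leq K^\epsilon.
\]
The real solutions of \eqref{eq:conic} form a set of area $O(K^{1+\epsilon})$, by \eqref{eq:quad}. Its boundary consists of $O(1)$ conic arcs of length $O(K)$, so its $K^\epsilon$-neighborhood also has area $O(K^{1+\epsilon})$. Hence only $O(K^{1-\epsilon})$ lattice solutions have no other lattice solution within distance $K^\epsilon$.

Next fix a lattice vector $e$ with $0<|e|\leq K^\epsilon$, and suppose that $\theta$ and $\theta+e$ are both solutions. Then $|\Theta(\zeta,e,\theta)|\lesssim K^{1+2\epsilon}$. The Gram identity
\[
\mathfrak q(e)\mathfrak q(\theta)=\Theta(\zeta,e,\theta)^2+(\det\mathfrak q)(e\wedge\theta)^2
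\]
confines $(\det\mathfrak q)(e\wedge\theta)^2$ to an interval of length $O(K^{2+4\epsilon})$. Thus $e\wedge\theta$, which lies in a coset of $\gamma\Z$, takes $O(K^{1/3+3\epsilon})$ values. Each value determines a line parallel to $e$, and this line carries $O(K^{1/3})$ solutions by \eqref{eq:quad}. Summing over $e$ gives $O(K^{2/3+5\epsilon})$ solutions, which is acceptable.

\noindent\textbf{Case 3: each $\zeta_j$ is within $K^{1/3}$ of an exceptional line $\ell_j$.}
Suppose that the angles between these three lines were all at most $K^{-3\epsilon}$. Since $|\omega(\zeta_1/|\zeta_1|)|\gtrsim K^{-2\epsilon}$, we would have
\[
|\Theta(\zeta_1,\zeta_2,\zeta_3)|=|\zeta_1||\zeta_2||\zeta_3|\,\big|\omega(\zeta_1/|\zeta_1|)+O(K^{-3\epsilon})\big|\gtrsim K^{3-8\epsilon},
\]
in contradiction with \eqref{eq:four}. So two of the lines, say $\ell_1$ and $\ell_2$, form a larger angle. Use the third pairing. One of its pairs determines $\zeta_1+\zeta_2=k_4-k_3$, and the other determines $\zeta_1-\zeta_2=k_1-k_2$. For given $\ell_1,\ell_2$, either one confines $\zeta_1$ to a set of diameter $O(K^{1/3+3\epsilon})$. In total there are $O(K^{2/3+10\epsilon})$ possibilities, which is again acceptable.
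\end{proof}

\subsection{Bilinear estimates}
Fix $0<\mu\leq1$ and $N\geq1$. For a finite set $\cT\subset\Lambda\times\Lambda$, let $\fb(\cT)$ be the least constant such that
\[
N\int_0^{1/N}\sum_k\Big|\sum_{\substack{(b,c)\in\cT\\b+c=k}}m(b,c)e^{it(\omega_\mu(b)+\omega_\mu(c))}g_1(b)g_2(c)\Big|^2dt\leq\fb(\cT)\|g_1\|_{\ell^2}^2\|g_2\|_{\ell^2}^2
\]
whenever $|m|\leq1$. This constant can be localized. Suppose that we partition the ranges of $b$ and $c$, and that $\cT$ links each piece to $O(1)$ pieces of the other partition. By the triangle and Cauchy-Schwarz inequalities, it then suffices to bound $\fb$ for one pair of pieces.

Expanding the square against $\chi(Nt)$ gives a sum over the quadruples with
\begin{gather*}
(b,c),(b',c')\in\cT,\qquad b+c=b'+c'=:-a,\qquad|\Psi|\leq N,\\
\Psi:=\omega_\mu(b)+\omega_\mu(c)-\omega_\mu(b')-\omega_\mu(c').
\end{gather*}
Write $h:=b-b'=c'-c$ and $\Phi:=\Omega_\mu(b,c)$. We apply Lemma \ref{lem:pair} with the pairings
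\[
\text{(I)}\ \{b,c\},\{b',c'\};\qquad\text{(II)}\ \{b,c'\},\{b',c\};\qquad\text{(III)}\ \{b,b'\},\{c,c'\}.
\]
We always count with the first pair fixed. The other count follows by exchanging primed and unprimed letters in (I) and (II), and $b$ with $c$ in (III). In (II) and (III), $\Phi$ and $\Psi$ are quadratic polynomials in the remaining variable $c$, and
\begin{equation}\label{eq:grad}
\nabla\Phi=\nabla\omega_\mu(c)-\nabla\omega_\mu(a),\qquad
\nabla\Psi=\begin{cases}\nabla\omega_\mu(c)-\nabla\omega_\mu(b')&\text{in (II)},\\-\sH(c+h/2)h&\text{in (III)}.\end{cases}
\end{equation}

\begin{lem}\label{lem:crude}
If $|b|,|c|\lesssim N$ and $|\xi_b+\xi_c|\gtrsim N$ on $\cT$, then $\fb(\cT)\lesssim N$.
\end{lem}
\begin{proof}
Use (I). There are $O(N)$ values of $\xi_{b'}$. The second derivative of $\Psi$ in $\eta_{b'}$ is $2\xi_a$, so \eqref{eq:quad} leaves $O(1)$ values of $\eta_{b'}$ for each of them.
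\end{proof}

\subsubsection{Comparable frequencies}
\begin{prop}\label{prop:comp}
For each $A\geq1$ there is $r>0$ with the following property. Let $k_1+k_2+k_3=0$ in $\R^2$, with
\[
A^{-1}N\leq|k_j|\leq AN,\qquad\max_j|\xi_j|\geq A^{-1}N,\qquad\max_j(\mu\xi_j^2+\eta_j^2)\geq A^{-2}N^2.
\]
Then these vectors can be labeled $a_0,b_0,c_0$ so that, for all $L>0$,
\[
\fb\big(\{(b,c):|b-b_0|\leq rN,\ |c-c_0|\leq rN,\ |\Omega_\mu(b,c)|\leq L\}\big)\lesssim_A1+L/N^2.
\]
\end{prop}
\begin{proof}
If we allow $\mu=0$, the admissible points $(\mu,k_1/N,k_2/N,k_3/N)$ form a compact set. It therefore suffices to fix one base point and to find a labeling that works in a small neighborhood of it, with $\mu$ varying as well. The radius $r$ and the constants may depend on the base point. We may assume $N\geq1/r$, since otherwise the set has $O(1)$ elements.

\noindent\textbf{Case 1: the base point is not resonant.}
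The set is empty unless $L\gtrsim N^3$. Choose $a_0$ with $|\xi_{a_0}|\gtrsim N$ and apply Lemma \ref{lem:crude}.

\noindent\textbf{Case 2: the base point is resonant, and its three gradients are not collinear.}
Take any labeling and use (II). By \eqref{eq:grad}, Lemma \ref{lem:conics} applies with $\cB=N^2$ and $\cJ=N^4$.

\noindent\textbf{Case 3: the base point is resonant, and its three gradients are collinear.}
By Lemma \ref{lem:geom}, the differences of the gradients at the base point are nonzero multiples of $e^\perp$. The lemma also lets us choose the labeling so that $e\cdot\sH(b_0)e$ and $e\cdot\sH(c_0)e$ are nonzero there. Quadruples with $h=0$ contribute $O(1)$ by (I). For $h\neq0$, the identity
\[
\Psi=h\cdot\big(\nabla\omega_\mu(b-h/2)-\nabla\omega_\mu(c+h/2)\big)
\]
gives $|h\cdot e^\perp|\lesssim r|h|+N^{-1}\lesssim r|h|$. Now use (III). Since $h$ is nearly parallel to $e$, we have $|e\cdot\nabla\Psi|\approx N|h|$, while $\nabla\Phi$ has size $N^2$ and is nearly parallel to $e^\perp$. Lemma \ref{lem:conics} applies with $\cB=N|h|$ and $\cJ=N^3|h|$, and gives the count $O(1+L/N^2)$.
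\end{proof}

\subsubsection{Low output frequency}
\begin{prop}\label{prop:low}
Suppose that on $\cT$
\[
|\xi_b|\approx N,\qquad\mu\xi_b^2+\eta_b^2\approx N^2,\qquad|b+c|\approx M,\qquad|\Omega_\mu(b,c)|\leq L.
\]
There is $\kappa_0>0$, depending only on $\gamma$ and these implicit constants, such that for $1\leq M\leq\kappa_0N$
\[
\fb(\cT)\lesssim(N/M)^{\frac23}+L/M^2.
\]
\end{prop}
\begin{proof}
We choose first a large constant $C_1$, then a small constant $\kappa_1$, and finally $\kappa_0$. Localize $b$ and $c$ to squares of side $\kappa_1M$. Fix one pair $(b_0,c_0)\in\cT$ in these squares, and put $a_0=-b_0-c_0$.

In (II) there are $O(M)$ values of $\xi_c$, and the second derivative of $\Psi$ in $\eta_c$ is $2(\xi_{c'}-\xi_b)$, which has size $N$. Hence $\fb\lesssim M$. This proves the claim unless
\begin{equation}\label{eq:range}
M\geq N^{\frac25},\qquad L\leq\kappa_1M^3,
\end{equation}
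which we now assume.

\noindent\textbf{Case 1: $|\det\sH(b_0)|\geq C_1NM$.}
Since $\Omega_\mu(b_0,c_0)=-\nabla\omega_\mu(b_0)\cdot a_0+O(NM^2)$, we have $|\nabla\omega_\mu(b_0)\cdot a_0|\lesssim NM^2$. On the other hand, $|\nabla\omega_\mu(b_0)\cdot b_0|=3|\omega_\mu(b_0)|\approx N^3$. Therefore $|b_0\wedge a_0|\approx NM$. In (II), for all real $c$ in its square,
\[
\nabla\Phi=\tfrac12\sH(b_0)b_0+O(NM),\qquad\nabla\Psi=-\sH(b_0)(c+b')+O(M^2),
\]
and $c+b'=-a_0+O(\kappa_1M)$. It follows that
\[
|\nabla\Phi\wedge\nabla\Psi|\geq\tfrac12|\det\sH(b_0)|\,|b_0\wedge(c+b')|-O(N^2M^2)\gtrsim N^2M^2.
\]
Lemma \ref{lem:conics} with $\cB=NM$ gives the count
\[
\Big(1+\frac N{M^2}+\frac L{NM}\Big)\Big(1+\frac N{M^2}\Big)\lesssim\Big(\frac NM\Big)^{\frac23}+\frac L{M^2},
\]
where we used \eqref{eq:range}.

\noindent\textbf{Case 2: $|\det\sH(b_0)|<C_1NM$.}
By \eqref{eq:hess} and the hypotheses, $\mu\approx1$. We use the symmetrizing coordinates of \cite{GH},
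\[
p=\sqrt\mu\,\xi+\eta/\sqrt3,\qquad q=\sqrt\mu\,\xi-\eta/\sqrt3,\qquad2\sqrt\mu\,\omega_\mu=p^3+q^3.
\]
This change of variables has bounded distortion, and $\det\sH=12pq$. After possibly exchanging $p$ and $q$, we have $|p|\approx N$ and $|q|\lesssim M$ on both squares. Up to the common factor $3/(2\sqrt\mu)$,
\begin{equation}\label{eq:pq}
\Phi=p_ap_bp_c+q_aq_bq_c,\qquad-\Psi=p_ap_h(p_b-p_{c'})+q_aq_h(q_b-q_{c'}).
\end{equation}
Hence $|p_a|\lesssim M^3/N^2$ and $|q_a|\approx M$ on $\cT$. Moreover, $|\partial_p\Phi|\approx N^2$ and $|\partial_q\Phi|\lesssim M^2$ on the square of $c$.

\noindent\underline{Subcase 2a: $M^3\leq N^2$.}
As $|p_a|\lesssim1$, we may localize $p_b$ and $p_c$ further to unit intervals. Then \eqref{eq:pq} gives $|q_b-q_{b'}||q_b-q_{c'}|\lesssim N/M$. For fixed $b,c$, one of $b',c'$ therefore lies in a given rectangle of dimensions $O(1)\times O((N/M)^{1/2})$. Pairing (I) gives $\fb\lesssim(N/M)^{1/2}$.

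For $M^3>N^2$ we divide the quadruples into two classes.

\noindent\underline{Subcase 2b: $M^3>N^2$ and $|q_b-q_{c'}|\geq M^2/N$.}
Use (II), and recall that $b'-c=b-c'$. On the whole square, $|q_c+q_{b'}|\approx M$ and $|p_c+p_{b'}|\lesssim\kappa_1M$. Thus
\[
|\partial_q\Psi|\approx|q_c^2-q_{b'}^2|\gtrsim M^3/N,\qquad|\partial_p\Psi|\approx|p_c^2-p_{b'}^2|\lesssim\kappa_1NM.
\]
For small $\kappa_1$, Lemma \ref{lem:conics} applies with $\cJ=NM^3>N^3$ and $\cB=NM$. The count is $O(1+L/M^2)$.

\noindent\underline{Subcase 2c: $M^3>N^2$ and $|q_b-q_{c'}|<M^2/N$.}
If such a quadruple exists, then $q=-q_{a_0}/2+O(\kappa_1M)$ on both squares. Hence $|q_aq_bq_c|\approx M^3$, and \eqref{eq:range} forces $|p_a|\approx M^3/N^2$. The formula for $\Psi$ in \eqref{eq:pq} now yields $|p_h|\lesssim1+|q_h|$.

Put $\rho=(N/M)^{1/3}$. The quadruples with $|h|\leq\rho$ contribute $O(\rho^2)$ by (I). For the others, $|q_h|\approx|h|$, and we use (III). Then $|\partial_q\Psi|\approx M|h|$ and $|\partial_p\Psi|\lesssim N|h|$. Lemma \ref{lem:conics} applies with $\cJ=N^2M|h|$ and $\cB=N|h|$, so that
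\[
N^3/\cJ\leq\rho^2,\qquad\fd\leq\rho^2+L/(NM).
\]
If $L\geq N^2$, then $1+\fd\lesssim L/(NM)$, and the count is $\lesssim\rho^2L/(NM)\leq L/M^2$. If $L<N^2$, the bounds on $\nabla\Phi$ show that the $p$-coordinates of two admissible points $c$ differ by $\lesssim(L+M^2\fd)/N^2\lesssim1$. The count is then $\lesssim1+\fd\lesssim\rho^2+L/M^2$.
\end{proof}

\subsubsection{Rescaling}
Let $1\leq X\leq N$ be dyadic, and put
\begin{equation}\label{eq:scale}
k^*:=(N\xi/X,\eta),\qquad\mu:=(X/N)^2,\qquad\text{so that}\qquad\omega_\mu(k^*)=(N/X)\,\omega(k).
\end{equation}
The new lattice has $\alpha=N/X$. A time interval of length $1/X$ becomes one of length $1/N$, and $|\Omega|\leq L$ becomes $|\Omega_\mu|\leq LN/X$. Suppose that $f_1,f_2$ have spectrum in $|\xi|\lesssim X$, and that $|m|\leq\mathbf 1_\cT$ on the product of their spectra. Apply Lemma \ref{lem:transfer} on intervals of length $1/X$ and sum. This gives
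\begin{equation}\label{eq:bil}
\|B_m(f_1,f_2)\|_{L^2_{t,x,y}}\lesssim\fb(\cT^*)^{\frac12}\|f_1\|_{Z^4}\|f_2\|_{Z^4},
\end{equation}
where $\cT^*$ is the image of $\cT$ under \eqref{eq:scale}.

\section{Energy estimates}\label{sec:energy}
The goal of this section is the following bound for the right-hand side of \eqref{eq:energy}.

\begin{prop}\label{prop:main}
Suppose that $\|u_j\|_{L^\infty_tH^1}+\|\langle\nabla\rangle u_j\|_{Z^6}\leq R$ for $1\leq j\leq n$. Let $w\in L^\infty_tH^1$ have zero $x$-mean, and put $W=|D_x|^{-1/2}w$. Then for every interval $J\subset[0,1]$,
\[
\Big|\int_J\int_{\T^2}u_1\cdots u_n\,w_+^2\Big|\leq C(n,R)\|W\|_{Z^6}^2.
\]
\end{prop}

By truncating in frequency and passing to the limit, we may assume that all functions are trigonometric polynomials. It suffices to treat the expression \eqref{eq:V}.

\subsection{The coefficient $V_K$}
Let $\delta=\frac1{200}$ and
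\[
\nu_K(t):=K^{\frac12+\delta}\big(\|V_K(t)\|_{L^4_yL^\infty_x}+K^{-3}\|\partial_tV_K(t)\|_{L^4_yL^\infty_x}\big).
\]
\begin{lem}\label{lem:V}
We have $\|V_K\|_{L^\infty_{t,x,y}}\lesssim K^{1/2}$ and $\|\nu_K\|_{L^4}\lesssim1$.
\end{lem}
\begin{proof}
By the Cauchy-Schwarz inequality, each factor of $V_K$ is $O(\log^{1/2}(2K))$ in $L^\infty_{t,x,y}$. Proposition \ref{prop:L4} gives
\begin{equation}\label{eq:uK}
\|\Pi_Ku_j\|_{L^4_{t,y}L^\infty_x}\lesssim K^{-\frac12-\frac1{160}}.
\end{equation}
This proves the bounds for $V_K$. In $\partial_tV_K$ we substitute $\partial_tu_j=-\partial_x\Delta u_j+\partial_xF_j$. The first term costs $K^3$, and \eqref{eq:uK} still applies to the factor containing $u_2$. For the second term we use $\|\partial_x\Pi_{\leq K}F_j\|_{L^\infty_{x,y}}\lesssim K^2\|F_j\|_{L^2}$, and the same bound with $\Pi_K$, and put all other factors in $L^\infty$.
\end{proof}

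Define
\[
\psi_K:=1+\big(\mathcal M(\nu_K^4)\big)^{\frac12},\qquad\|f\|_{(K)}^2:=\int_0^1\psi_K[f]^2\,dt.
\]
The weak type $(1,1)$ inequality shows that $\psi_K$ is bounded in $L^{2,\infty}(0,1)\subset L^{3/2}(0,1)$. Therefore, uniformly in $K$,
\begin{equation}\label{eq:orth}
\sum_N\|\Pi_Nf\|_{(K)}^2\lesssim\|f\|_{Z^6}^2,\qquad\sum_N\|\Pi_Nf\|_{Z^4}^4\leq\|f\|_{Z^6}^4.
\end{equation}

\subsection{Estimates for the normal form}
\begin{lem}\label{lem:nfest}
Let $f_1,f_2,f_3$ have finite spectrum in $|\xi|\lesssim X$. Assume that the spectrum of $f_3$ lies in $\{|k|\lesssim M,\ |\xi|\approx X'\}$ for some dyadic $X'\geq1$, that $K\lesssim M$, and that $L_0\geq KM^2$. Let $\cT_L$ be the set of pairs $(b,c)$ from the spectra of $f_1,f_2$ such that $|\Omega(b,c)|\leq L$ and $-b-c$ is within $2nK$ of the spectrum of $f_3$. If $\fb(\cT_L^*)\lesssim\beta^2L$ for all $L\geq L_0$, then
\[
\Big|\int_J\!\int f_1f_2f_3V_K\Big|\lesssim K^{-\delta}\Big(\beta\Big(\frac{L_0}K\Big)^{\frac12}+\frac{XMK}{L_0}\Big)\|f_1\|_{Z^4}\|f_2\|_{Z^4}\|f_3\|_{(K)}.
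\]
\end{lem}
\begin{proof}
Normalize the three norms to $1$, and apply Lemma \ref{lem:nf} with $G=f_3V_K$. We may restrict $m_0$ to $\cT_{L_0}$ and $m_L$ to $\cT_L$. Write $\cL G=(\cL f_3)V_K+G'$. Here $G'$ consists of $f_3\partial_tV_K$ and of products with three spatial derivatives, at least one of which falls on $V_K$. By \eqref{eq:fV} and Bernstein's inequality,
\[
\|G\|_{L^2_{t,x,y}}+(KM^2)^{-1}\|G'\|_{L^2_{t,x,y}}\lesssim K^{-\frac12-\delta}.
\]
By \eqref{eq:bil}, the near-resonant term and the terms containing $G'$ contribute
\[
\lesssim K^{-\frac12-\delta}\beta\Big(L_0^{\frac12}+KM^2\sum_{L>L_0}L^{-\frac12}\Big)\lesssim K^{-\frac12-\delta}\beta L_0^{\frac12}.
\]
For the other terms we use the fixed-time bound
\[
\Big|\int g_3B_m(g_1,g_2)\Big|\lesssim\|\hat g_3\|_{\ell^1}\|g_1\|_{L^2}\|g_2\|_{L^2}\lesssim M\prod_{j}\|g_j\|_{L^2},
\]
which holds when $|m|\leq1$ and $g_3$ has spectrum in $|k|\lesssim M$. Since $\|\cL f_j\|_{L^2}\lesssim X[f_j]$, the terms containing some $\cL f_j$ contribute $\lesssim XML_0^{-1}\|V_K\|_{L^\infty}$. The boundary terms obey the same bound, by \eqref{eq:sup} with $p=4,4,2$. Lemma \ref{lem:V} completes the proof.
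\end{proof}

\subsection{Proof of the multilinear estimate}
\begin{proof}[Proof of Proposition \ref{prop:main}]
Write $w_+=\sum_Xw_X$, where $w_X$ has spectrum in $X\leq\xi<2X$. By symmetry, we have to sum
\[
\int_J\!\int w_Xw_Y\,\Pi_{N_3}u_1\,V_K\qquad\text{over }Y\leq X,\quad K\leq N_3.
\]
Both copies of $w$ have positive $x$-frequency, so only $X\lesssim N_3$ contributes. Let $C_*$ be a large constant, which is fixed last.

\noindent\textbf{Case 1: $Y\leq C_*K$.}
Put $w_X,w_Y$ in $L^4_{t,y}L^2_x$ and the other two factors in $L^4_{t,y}L^\infty_x$. Lemma \ref{lem:zyg}, Lemma \ref{lem:V} and \eqref{eq:uK} give the bound $(XY)^{1/2}(N_3K)^{-1/2-\delta}\|W\|_{Z^4}^2$. The sum over $X$ and $Y$ is $\lesssim(N_3K)^{-\delta}\|W\|_{Z^4}^2$, which is summable.

\noindent\textbf{Case 2: $Y>C_*K$.}
Only the part of $\Pi_{N_3}u_1$ with $X/2\leq-\xi\leq5X$ contributes. Call it $\phi_3$, and decompose the other two factors into $\phi_1=\Pi_{N_1}w_X$ and $\phi_2=\Pi_{N_2}w_Y$. Thus
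\begin{equation}\label{eq:weights}
[\phi_1]\lesssim X^{\frac12}[\Pi_{N_1}W],\qquad[\phi_2]\lesssim Y^{\frac12}[\Pi_{N_2}W],\qquad[\phi_3]\lesssim N_3^{-1}[\Pi_{N_3}\langle\nabla\rangle u_1].
\end{equation}
Put $N=\max N_j$. Each of $X,N_1,N_2,N_3$ is $\gtrsim Y$ and at most $N$. The two largest $N_j$ are comparable. We use the scaling \eqref{eq:scale}. On the spectra of $\phi_1$ and $\phi_3$ we have $|\xi^*|\approx|k^*|\approx N$. On that of $\phi_2$,
\[
|k^*|\approx M_2:=\max(N_2,NY/X).
\]
On the spectrum of $V_K$ we have $|k^*|\lesssim KN/X\leq M_2/C_*$.

In each of the following subcases we apply Lemma \ref{lem:nfest}, with $(f_1,f_2,f_3)$ a rearrangement of $(\phi_1,\phi_2,\phi_3)$, with some $M$ satisfying $Y\lesssim M\leq N$, and with
\[
L_0:=KM^{\frac43}N^{\frac23}.
\]
Let $\kappa_0$ be given by Proposition \ref{prop:low}, and decrease it if necessary.

\noindent\underline{Subcase 2a: $N_3\leq\kappa_0N$.}
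Take $f_3=\phi_3$ and $M=N_3$. Here $N_1\approx N_2\approx N$. Both $\omega(b)$ and $\omega(c)$ are positive, their sum is $\gtrsim XN^2$, and $|\omega(b+c)|\lesssim XN_3^2$. Hence $\cT_L$ is empty unless $L\gtrsim XN^2$. Lemma \ref{lem:crude} gives $\fb(\cT_L^*)\lesssim L/(XN)$.

\noindent\underline{Subcase 2b: $N_3>\kappa_0N$ and $M_2\leq\kappa_0N$.}
Take $f_1=\phi_1$, $f_3=\phi_2$ and $M=M_2$. Here $N_1\approx N$ and $|b^*+c^*|\approx M$, with constants independent of $\kappa_0$ and $C_*$. Proposition \ref{prop:low} gives, for $L\geq L_0$,
\[
\fb(\cT_L^*)\lesssim\Big(\frac NM\Big)^{\frac23}+\frac{LN}{XM^2}\lesssim\frac{LN}{XM^2}.
\]

\noindent\underline{Subcase 2c: $N_3>\kappa_0N$ and $M_2>\kappa_0N$.}
Take $M=N$. If $k_1,k_2$ are contributing frequencies of $\phi_1,\phi_2$, then $k_1^*,k_2^*,-k_1^*-k_2^*$ satisfy the hypotheses of Proposition \ref{prop:comp} with $A=A(\kappa_0)$. Let $r$ be the corresponding radius, and split each $\phi_j$ into $O(1)$ pieces whose rescaled spectra lie in squares of side $rN/10$. We now fix $C_*$ so large that the rescaled spectrum of $V_K$ lies in $|k^*|\leq rN/10$. Every contributing triple of squares is then within $rN$ of a triple as above. We let $f_1,f_2,f_3$ be the pieces that the proposition labels $b_0,c_0,a_0$. Again $\fb(\cT_L^*)\lesssim LN/(XM^2)$ for $L\geq L_0$.

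In all three subcases we may therefore take
\[
\beta=\frac{N_3}{M(XN)^{1/2}}.
\]
The two terms in Lemma \ref{lem:nfest} become
\[
\beta\Big(\frac{L_0}K\Big)^{\frac12}=\frac{N_3}{(XN)^{1/2}}\Big(\frac NM\Big)^{\frac13},\qquad\frac{XMK}{L_0}=\frac XN\Big(\frac NM\Big)^{\frac13}.
\]
The first dominates, since $X\lesssim N_3\leq N$. With the weights in \eqref{eq:weights}, the total factor is
\[
K^{-\delta}\,\frac{(XY)^{1/2}}{N_3}\cdot\frac{N_3}{(XN)^{1/2}}\Big(\frac NM\Big)^{\frac13}\lesssim K^{-\delta}\Big(\frac YN\Big)^{\frac16}.
\]
It multiplies the norms of $\Pi_{N_1}W$, $\Pi_{N_2}W$ and $\Pi_{N_3}\langle\nabla\rangle u_1$, of which two are $Z^4$ norms and one is $\|\cdot\|_{(K)}$.

Fix $K$, the position of the norm $\|\cdot\|_{(K)}$, and the ratios of $N$ to $X,Y,N_1,N_2,N_3$. By H\"older's inequality with exponents $4,4,2$ and \eqref{eq:orth}, the sum over $N$ of the products of norms is $\lesssim\|W\|_{Z^6}^2$. If $N/Y=2^j$, there are $O((1+j)^4)$ choices for the other ratios. The series $\sum_{K}\sum_{j\geq0}K^{-\delta}2^{-j/6}(1+j)^4$ converges, and the proposition follows.
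\end{proof}

\section{Well-posedness in the energy space}\label{sec:wp}
\subsection{Bounds for finite energy solutions}
\begin{lem}\label{lem:apriori}
Let $0<T\leq1$, and let $u$ be a solution with $\|u\|_{L^\infty([0,T],H^1)}\leq R$. Extend $u$ by $S(t)u(0)$ for $t<0$, and take all norms over $[T-1,T]$. For $4\leq p<\infty$ and $\sigma=\frac12+\frac1{2p}$,
\[
\|u\|_{L^p_tL^\infty_yH^\sigma_x}+\|\langle\nabla\rangle u\|_{Z^6}\leq C(R,p).
\]
\end{lem}
\begin{proof}
We have $\cL u=-\partial_x(\mathbf 1_{t>0}P(u))$, and $P(u)$ is bounded in $H^{19/20}$. Hence $\|\Pi_Ku\|_{Z^4}\lesssim K^{-19/20}$. The $x$-mean of $u$ is bounded, because $H^1_y\subset L^\infty_y$. Let $u^\sharp$ be the rest of $u$. Bernstein's inequality in $y$ and Lemma \ref{lem:zyg} give
\[
\|\Pi_Ku^\sharp\|_{L^4_tL^\infty_yL^2_x}\lesssim K^{\frac14-\frac{19}{20}}\log(2K)\lesssim K^{-\frac23},\qquad\|\Pi_Ku^\sharp\|_{L^\infty_tL^\infty_yL^2_x}\lesssim K^{-\frac12}.
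\]
The norm in $L^p_t$ is therefore $\lesssim K^{-\frac12-\frac2{3p}}$, which is summable against $K^\sigma$. In particular $u\in L^p_tL^\infty_{x,y}$ for all finite $p$. By the chain rule, $P(u)\in L^6_tH^1$.
\end{proof}

\subsection{Proof of the Lipschitz estimate}
\begin{proof}[Proof of Theorem \ref{thm:lip}]
Let $0<t\leq\min(T,1)$. Extend $u,\tilde u$ as in Lemma \ref{lem:apriori}, and take the norms over $[t-1,t]$. For $\sigma>\frac12$, the space $H^\sigma_x$ is an algebra and acts on $H^{-1/2}_x$ by multiplication. The lemma with $p=12\deg(P)$ thus bounds $z$ in $L^{12}_tL^\infty_yH^\sigma_x$. By \eqref{eq:diff},
\[
[W]\lesssim\big(1+\|z\|_{L^\infty_yH^\sigma_x}\big)\|W\|_{L^2},\qquad\text{so}\qquad\|W\|_{Z^6}\lesssim\|W\|_{L^{12}_tL^2}.
\]
Integrate \eqref{eq:energy} over $J=[0,t]$, and apply Proposition \ref{prop:main} to each monomial of $z$. Since $\|W\|_{L^2}$ is constant for negative times, we obtain
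\[
\|W(t)\|_{L^2}^{12}\lesssim\|W(0)\|_{L^2}^{12}+\int_0^t\|W(t')\|_{L^2}^{12}\,dt'.
\]
Gr\"onwall's inequality proves the theorem for $t\leq1$. The general case follows by iteration.
\end{proof}

\subsection{Proof of well-posedness and global regularity}
We pass from uniqueness to well-posedness by the compactness argument that is familiar for Schr\"odinger equations \cite[Chapter 3]{Ca}. Negative times are covered by the symmetry $(t,x)\mapsto(-t,-x)$.

\begin{proof}[Proof of Theorem \ref{thm:lwp}]
(a) Uniqueness follows from Theorem \ref{thm:lip}. For existence, let $u_N$ solve the finite-dimensional system $\cL u_N+\partial_x\Pi_{\leq N}P(u_N)=0$ with data $\Pi_{\leq N}g$. It conserves mass and energy. As long as $\|u_N\|_{H^1}\leq2R$, the derivative $\partial_tu_N$ is bounded in $H^{-2}$, and interpolation gives
\[
\|u_N(t)-u_N(t')\|_{L^2}\lesssim|t-t'|^{\frac13}.
\]
The functional $\int\mathcal P(u)$ is Lipschitz for the $L^2$ distance on bounded subsets of $H^1$. The conservation laws therefore give $\|u_N(t)\|_{H^1}^2\leq R^2+C(R)|t|^{1/3}$. So the bound $2R$ holds on an interval $[-T,T]$ with $T=T(R)$.

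By the Arzel\`a-Ascoli theorem, a subsequence converges in $C([-T,T],L^p)$ for all $p<\infty$. The limit is a solution $u\in L^\infty_tH^1$ that conserves mass and satisfies $E(u(t))\leq E(g)$. Solving backward from $u(t)$ and using uniqueness gives the reverse inequality, after decreasing $T$ if necessary. Hence $\|u(t)\|_{H^1}$ is continuous. Together with weak continuity, this gives $u\in C([-T,T],H^1)$.

(b) Let $g_j\to g$ in the ball. By the same compactness and by uniqueness, $u_j\to u$ in $C([-T,T],L^p)$ for all $p<\infty$. If $t_j\to t$, then $u_j(t_j)\to u(t)$ weakly in $H^1$, and the norms converge by conservation of energy. Thus $u_j(t_j)\to u(t)$ in $H^1$, which proves uniform convergence.

(c) We use the classical theory \cite{Ka1,KP}. For $s>2$, it provides a local solution in $C_tH^s$, which can be continued as long as $\|u\|_{W^{1,\infty}}$ stays bounded. This solution agrees with the one in (a). It therefore suffices to bound $\|u\|_{W^{1,\infty}}$ on each compact interval on which the $H^1$ solution exists.

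Following an idea of Kato \cite{Ka2}, we estimate the time derivative. Since $s\geq\frac52$, the equation gives $\||D_x|^{-1/2}(u(\tau)-g)\|_{L^2}\leq C\tau$ for small $\tau>0$. Apply Theorem \ref{thm:lip} to $u$ and $u(\cdot+\tau)$, divide by $\tau$, and let $\tau\to0$ in each Fourier coefficient. By Fatou's lemma,
\[
\sup_t\big\||D_x|^{\frac12}\big(\Delta u+P(u)\big)\big\|_{L^2}<\infty
\]
on the compact interval. As $P(u)$ is bounded in $H^{1/2}$, the function $|D_x|^{1/2}\Delta u$ is bounded in $L^2$. Because $\sum_{\xi\neq0}|\xi|^{-1}|k|^{-2}<\infty$, this bounds the part of $u$ with $\xi\neq0$ in $W^{1,\infty}$. The $x$-mean is independent of time and belongs to $H^s_y\subset W^{1,\infty}_y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
By Theorem \ref{thm:lwp}, it suffices to bound the $H^1$ norm. In case (a), $\mathcal P$ is bounded above, so the bound follows from the conservation laws. In case (b), the integrals of the linear and quadratic terms of $\mathcal P$ are conserved. For $\|g\|_{H^1}\leq1$ this gives
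\[
\|u\|_{H^1}^2\leq C(P,\gamma)\big(\|g\|_{H^1}^2+\|u\|_{H^1}^3+\|u\|_{H^1}^{\deg(P)+1}\big),
\]
and a continuity argument applies.

In case (c) we use Weinstein's inequality \cite{We}, which states that $\|f\|_{L^4}^4\leq2\|Q\|_{L^2}^{-2}\|f\|_{L^2}^2\|\nabla f\|_{L^2}^2$ on $\R^2$. Take a smooth cutoff with values in $[0,1]$ that is supported in a period cell and equals $1$ on all but a small fraction of it. Apply the inequality to its products with the translates of $u$, and average over the translations. For every $\epsilon>0$ we obtain
\[
\|u\|_{L^4(\T^2)}^4\leq(2+\epsilon)\|Q\|_{L^2}^{-2}\|u\|_{L^2}^2\|\nabla u\|_{L^2}^2+C_\epsilon\|u\|_{L^2}^4.
\]
If $\|g\|_{L^2}<\|Q\|_{L^2}$ and $\epsilon$ is small, the mass and the energy therefore control $\|\nabla u\|_{L^2}$.
\end{proof}

\end{document}
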